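\documentclass[12pt]{amsart}
\usepackage[a4paper,textwidth=450pt,textheight=675pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\PP{\mathbb P}
\newcommand\Pb{\overline{\mathbb P}{}^{2}}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\cA{\mathcal A}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\rA{\mathsf A}
\newcommand\rH{\mathsf H}
\newcommand\rW{\mathsf W}
\newcommand\bx{\mathbf x}
\newcommand\GL{\operatorname{GL}}
\newcommand\End{\operatorname{End}}

\begin{document}
\title[Definite four-manifolds and quantum modular forms]{Instantons on definite four-manifolds and quantum modular forms}
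\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Euler characteristics of the moduli spaces of irreducible rank 2 instantons of all charges on any negative definite four-manifold with $b_1=0$, for any metric whose instantons are unobstructed. The answer depends only on the cohomology ring. For the projective plane with reversed orientation it counts \emph{indefinite} binary quadratic forms, which gives a real quadratic counterpart of Klyachko's class number formula.

For $S^4$ and all connected sums of reversed projective planes, with conformally K\"ahler metrics, we solve the same problem in every rank. The main tool is a formula for the Euler characteristics of quotients of framed moduli spaces by the compact group $U(r)$.

These results test $S$-duality on four-manifolds with $b^+=0$. In rank at least 2 the generating functions are never modular. They are quantum modular, and the failure of modularity comes from Eisenstein series of odd weight.
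\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An instanton on a closed oriented Riemannian four-manifold $X$ is a unitary connection with anti-self-dual curvature. Let $M^*_{r,c,\kappa}$ be the moduli space\footnote{We fix the determinant connection and divide by gauge transformations of determinant 1. The moduli spaces are not compactified.} of irreducible instantons of rank $r$, first Chern class $c$ and charge $\kappa=c_2-\frac{r-1}{2r}c^2$. The $S$-duality conjecture of C.~Vafa and E.~Witten \cite{VW} predicts modular behaviour for suitably corrected versions of
\[
\rH_{r,c}(q):=\sum_\kappa e(M^*_{r,c,\kappa})\,q^\kappa,
\]
where $e(\cdot)$ is the topological Euler characteristic. On an algebraic surface irreducible instantons correspond to stable vector bundles, and on a toric surface these can be counted by localization. The basic example is due to A.~A.~Klyachko \cite{Kly}. Write $H(\Delta)$ for the Hurwitz class number and $\sigma_j(k)=\sum_{d\mid k}d^j$.

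\begin{theorem}[Klyachko]\label{klyachko}
Let $X=\PP^2$ with the Fubini--Study metric and put $\Delta=4\kappa>0$. Then $e(M^*_{2,c,\kappa})$ is $3H(\Delta)$ for $c$ odd and $3H(\Delta)-\frac32\sigma_0(\kappa)$ for $c$ even.
\end{theorem}

A.~Gholampour, Y.~Jiang and M.~Kool \cite{GJK} extended this computation to weighted projective planes and again found mock modular forms of weight $3/2$ in examples. There is now a large literature on higher rank for rational surfaces \cite{Man,Ale} and on surfaces with a holomorphic 2-form \cite{TT,GK,AKL}. All of it concerns $b^+\geq1$. For closed manifolds with $b^+=b_1=0$, the only computation for all charges that we know of is M.~Furuta's theorem \cite{Fur} that $e(M^*_{2,0,k})=\sigma_0(k)$ on the round $S^4$.

In this paper we treat the case $b^+=b_1=0$. It differs from the case of algebraic surfaces in two ways:
\begin{enumerate}[i)]
\item Every line bundle carries an instanton, so reducible connections cannot be avoided by a choice of metric.
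\item The moduli spaces are not complex varieties. Their dimension is $4r\kappa-r^2+1$, which is odd when $r$ is even.
\end{enumerate}
In rank 2 these two features together determine the answer. Call a metric \emph{$c$-regular} if all rank 2 instantons with first Chern class $c$ are unobstructed. A generic metric is $c$-regular if $X$ is simply connected or if $c^2\not\equiv0 \bmod 4$ (Section \ref{sec:strata}). Put $E_j:=\sum_{k\geq1}\sigma_{j-1}(k)q^k$.

\begin{theorem}\label{rank2}
Let $X$ be a closed connected oriented smooth four-manifold with $b^+=b_1=0$, and let $c\in H^2(X,\Z)$. For any $c$-regular metric
\[
\rH_{2,c}(q)=\frac{e(X)}2\,E_1\sum_{\ell}q^{-\xi^2/4}+\frac14\sum_{\ell\,:\,\xi\neq0}(-\xi^2-1)\,q^{-\xi^2/4},
\]
where $\ell$ runs over $H^2(X,\Z)$ and $\xi:=2\ell-c$.
\end{theorem}

No symmetry or complex structure is assumed. For $X$ simply connected and $c=0$, the coefficient of $q$ can be read off from S.~K.~Donaldson's cobordism \cite{Don1}. The case of $\Pb$, the projective plane with reversed orientation, has an arithmetic meaning. Let $R(\Delta)$ be the number of integral forms $AX^2+BXY+CY^2$ with $A>0>C$ and discriminant $B^2-4AC=\Delta>0$.\footnote{For $\Delta$ not a square, $R(\Delta)$ is the sum of the periods of J.~H.~Conway's rivers \cite{Con} over all classes of forms of discriminant $\Delta$.}

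\begin{corollary}\label{river}
Let $X=\Pb$ with the Fubini--Study metric or a generic metric, and put $\Delta=4\kappa>0$. Then $e(M^*_{2,c,\kappa})$ is $\frac32R(\Delta)$ if $\Delta$ is not a square and $\frac32R(\Delta)+\frac12(\Delta-1)$ if it is.
\end{corollary}

In higher rank we consider the connected sum $X_n$ of $n\geq0$ copies of $\Pb$, so $X_0=S^4$. It is the one-point compactification of the blow-up of $\C^2$ in $n$ distinct points. Following N.~Buchdahl \cite{Buc}, we give it any smooth metric which is conformal to a K\"ahler metric on this blow-up. The round and Fubini--Study metrics are examples. We label bundles by $\gamma=(r,c,k)$, where $c=(c^{(1)},\ldots,c^{(n)})\in\Z^n$ and $k=-\mathrm{ch}_2=\kappa+|c|^2/2r$. Put $\bx^\gamma:=x^rt^cq^k$ with $t=(t_1,\ldots,t_n)$, and $e_\gamma:=(-1)^{r-1}e(M^*_\gamma)$.

\begin{theorem}\label{allrank}
On $X_n$, the three kinds of products
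\[
z:=\prod_\gamma(1-\bx^\gamma)^{r e_\gamma},\qquad w:=\prod_\gamma(1-\bx^\gamma)^{k e_\gamma},\qquad s_j:=\prod_\gamma(1-\bx^\gamma)^{c^{(j)}e_\gamma}
\]
satisfy
\[
1-z=xw\prod_{m\geq1}\frac{(1-q^mz^{m-1})^{n+1}}{(1-q^mz^{m+1})(1-q^mz^m)^n}\ \prod_{j=1}^n\sum_{b\in\Z}q^{b^2/2}\,t_j^b\,z^{b(b+1)/2}\,s_j^{-b-1/2}.
\]
This equation determines all $e(M^*_\gamma)$ by recursion on the rank.
\end{theorem}

For $S^4$ we also give a closed formula (Corollary \ref{sphere}). To discuss modularity we add the usual multiple cover terms, which are absent when $\gcd(r,c)=1$:
\[
\overline{\rH}_{r,c}(q):=\sum_{m\mid(r,c)}\frac{(-1)^{r-r/m}}{m^2}\,\rH_{r/m,c/m}(q^m).
\]
Let $q=e^{2\pi i\tau}$ and $D:=q\frac{d}{dq}$. Theta series are allowed to have polynomial insertions.

\begin{theorem}\label{modular}
Let $X=X_n$ and $r\geq2$.
\begin{enumerate}[i)]
\item Each $\overline\rH_{r,c}$ is a polynomial in the $D^lE_j$, whose coefficients are theta series of a coset of the lattice $A_{r-1}^{\oplus n}$.
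\item The $\overline\rH_{r,c}$ are linear combinations of the entries of a finite vector $F$ of holomorphic functions on the upper half plane satisfying
\[
F(\tau+1)=\rho F(\tau),\qquad F(-1/\tau)=\Omega(\tau)F(\tau).
\]
Here $\rho$ is a constant matrix and $\Omega$ is holomorphic on $\C\setminus(-\infty,0]$.
\item Neither $\rH_{r,c}$ nor $\overline\rH_{r,c}$ is a sum of quasimodular forms, even after multiplication by powers of $q$ and of the Dedekind function $\eta$.
\end{enumerate}
Parts ii) and iii) also hold for the series of Theorem \ref{rank2}.
\end{theorem}

Part ii) is quantum modularity in the sense of D.~Zagier \cite{Zag}, in its holomorphic vector-valued form. It takes the place of the mock modularity found for $b^+=1$. We expect a version of Corollary \ref{river} for all weighted projective planes with reversed orientation, but we do not treat orbifolds here.

Theorem \ref{rank2} uses the gluing theorem of C.~H.~Taubes, in the form recalled in Theorem \ref{gluing}. Theorem \ref{allrank} does not. For the above metrics on $X_n$ it gives a second, independent proof of the rank 2 formula. \\

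\noindent\textbf{Convention.} We write $(u;y):=\prod_{m\geq0}(1-uy^m)$ and $(L)_r:=\prod_{i=1}^r(1-L^i)$. The virtual Poincar\'e polynomial of a complex variety $Y$ is denoted by $[Y]\in\Z[L^{1/2}]$. It is normalized so that $[\C]=L$ and its value at $L^{1/2}=1$ is $e(Y)$. We call this substitution ``$L=1$''. Euler characteristic with compact support is denoted by $e_c$.

\section{Framed bundles on blow-ups of the plane}

Let $S_n$ be the blow-up of $\PP^2=\C^2\cup\ell_\infty$ in $n$ distinct points of $\C^2$. For a vector space $V$, let $B(V)$ be the moduli space of vector bundles $\mathcal E$ on $S_n$ with an isomorphism $\mathcal E|_{\ell_\infty}\cong V\otimes\mathcal O$. The part $B_\gamma\subset B(\C^r)$ with invariants $\gamma$ is a smooth quasi-projective fine moduli space, on which $\GL_r$ acts by changing the framing. The space $B(0)$ is a point.

\subsection{Framed bundles and instantons}

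The following result is due to Donaldson \cite{Don2} for $n=0$ and to Buchdahl \cite{Buc} in general. See \cite{Mat} for the comparison of topologies.

\begin{theorem}[Donaldson, Buchdahl]
The moduli space of instantons on $X_n$ with invariants $\gamma$ and a unitary frame at infinity is $U(r)$-equivariantly homeomorphic to $B_\gamma$.
\end{theorem}

Call $b\in B_\gamma$ \emph{irreducible} if its stabilizer in $U(r)$ consists of scalars. Then $M^*_\gamma$ is the quotient of the irreducible locus by the free action of $PU(r)$. It is a manifold whose dimension is congruent to $r-1$ modulo 2, so
\begin{equation}\label{ec}
e_\gamma=e_c(M_\gamma^*).
\end{equation}

Let $b\in B(V)$ have underlying bundle $\mathcal E$. This bundle is trivial on a general line, and every line meets $\ell_\infty$. Hence restriction to $\ell_\infty$ embeds $\End(\mathcal E)$ as a subalgebra $\cA_b\subset\End(V)$. The stabilizer of $b$ is $\cA_b\cap\GL(V)$, and idempotents of $\cA_b$ correspond to direct sum decompositions of $b$. When $V$ is Hermitian, we say that a subspace \emph{reduces} $b$ if the orthogonal projection onto it lies in $\cA_b$.

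\begin{lemma}\label{sums}
\begin{enumerate}[i)]
\item Let $G\subset\GL(V)$ be a diagonalizable subgroup with weight spaces $V_\chi$. Direct sum gives a bijective morphism $\prod_\chi B(V_\chi)\to B(V)^G$.
\item Let $V$ be Hermitian. Every $b\in B(V)$ is an orthogonal sum $\bigoplus_ib_i\otimes\C^{m_i}$, where the $b_i\in B(V_i)$ are irreducible and pairwise unitarily inequivalent. The classes of the $b_i$ and the $m_i$ are unique. The reducing subspaces are the spaces $\bigoplus_iV_i\otimes U_i$ with $U_i\subset\C^{m_i}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ and the projections onto the $V_\chi$ span the same subspace of $\End(V)$, which gives i). For ii), the $*$-algebra $\cA_b\cap\cA_b^*$ is a product of matrix algebras. Its minimal projections give the irreducible orthogonal summands of $b$. Two such summands are unitarily equivalent exactly when their projections are related by a partial isometry in this algebra, that is, when they lie in the same matrix factor.
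\end{proof}

\subsection{Virtual Poincar\'e polynomials}

Let $\Lambda$ be the lattice of triples $\gamma=(r,c,k)$ with $k\equiv|c|^2/2 \bmod \Z$. Define
\begin{align*}
Q(\gamma)&:=rk-\frac12\sum_jc^{(j)}(c^{(j)}+r-1)\in\Z,\\
\phi_L(z;q,t)&:=\frac{(Lq/z;q)}{(Lqz;q)}\cdot\frac{(q/z;q)^n}{(q;q)^n}\cdot\prod_{j=1}^n\sum_{b\in\Z}q^{b^2/2}(zt_j)^b.
\end{align*}
The next proposition is a repackaging of known formulae.

\begin{proposition}\label{classes}
The polynomial $[B_\gamma]$ is $L^{Q(\gamma)}$ times the coefficient of $t^cq^k$ in $\prod_{i=0}^{r-1}\phi_L(L^i;q,t)$.
\end{proposition}
\begin{proof}
Fix $r$ and put $y=L^rq$. By H.~Nakajima and K.~Yoshioka\footnote{They give the Betti numbers of a projective subvariety onto which the smooth moduli space retracts. The form used here follows by Poincar\'e duality.} \cite[Sect.~3]{NY}, the generating function for framed \emph{torsion free} sheaves on $S_0$ is $\prod_{i=1}^r(L^iy;y)^{-1}$. On $S_1$ it is multiplied by $(y;y)^{-r}\vartheta(t)$, where
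\[
\vartheta(t):=\sum_{a\in\Z^r}L^{\sum_{i<j}(a_i-a_j)(a_i-a_j+1)/2}\,q^{|a|^2/2}\,t^{a_1+\cdots+a_r}.
\]
Stratifying by reflexive hull as in \cite[Prop.~3.1]{Got} writes each of these series as the series for bundles times the series for finite length quotients of $\mathcal O^{\oplus r}$ on $S_n\setminus\ell_\infty$. This surface has class $L^2+nL$, so by \cite{Moz} the last series is $\prod_{i=1}^r(L^{2-i}y;y)^{-1}(L^{1-i}y;y)^{-n}$. For $n=0,1$ we obtain
\begin{equation}\label{product}
\sum_{c,k}[B_{(r,c,k)}]\,t^cq^k=\prod_{i=1}^r\frac{(L^{2-i}y;y)}{(L^iy;y)}\frac{(L^{1-i}y;y)^n}{(y;y)^n}\ \prod_{j=1}^n\vartheta(t_j).
\end{equation}

Now let $\pi:S_n\to S_{n-1}$ be the blow-up of the last point $p$. A framed bundle $\mathcal E$ on $S_n$ amounts to the framed bundle $\mathcal F=(\pi_*\mathcal E)^{**}$ together with an extension of $\mathcal F|_{S_{n-1}\setminus p}$ over the exceptional curve. A trivialization of $\mathcal F$ near $p$ identifies these extensions with those for the trivial bundle on $S_0$, and Chern characters add. Such trivializations exist Zariski locally on the moduli space of $\mathcal F$. So every blow-up multiplies the generating function by the same factor, and \eqref{product} holds for all $n$.

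Finally, if $d=\sum a_i$, the exponent of $L$ in $\vartheta$ equals
\[
\tfrac r2|a|^2+\sum_i(r-i)a_i-\tfrac12d(d+r-1).
\]
This turns \eqref{product} into the stated formula.
\end{proof}

\section{Quotients by the unitary group}

For a linear form $\lambda:\Lambda\to\Z$ define
\[
\rA:=\sum_\gamma\frac{[B_\gamma]}{(L)_r}\,\bx^\gamma,\qquad\rA_\lambda:=\sum_\gamma L^{\lambda(\gamma)}\frac{[B_\gamma]}{(L)_r}\,\bx^\gamma.
\]
Both series have constant term 1. By Proposition \ref{classes}, only $k\geq0$ occurs, with finitely many $c$ for each $(r,k)$. We write $\mathrm{rk}$ for the form $\gamma\mapsto r$. In this section we show that $\rA$ determines the Euler characteristics of the non-algebraic spaces $M^*_\gamma$.

\begin{theorem}\label{unitary}
The coefficients of $\rA_\lambda/\rA$ have no pole at $L=1$, and
\[
\frac{\rA_\lambda}{\rA}\Big|_{L=1}=\prod_\gamma(1-\bx^\gamma)^{\lambda(\gamma)e_\gamma}.
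\]
\end{theorem}

The proof adds a cyclic vector, a device we borrow from M.~Reineke's work on quiver moduli \cite{Rei}. Our notion of cyclicity involves the Hermitian metric, so it is only semi-algebraic. The main step is to write the cyclic locus as an alternating sum of complex varieties.

We use $e_c$ for semi-algebraic sets and their quotients by compact groups. It is additive and invariant under semi-algebraic bijections, and it can be computed fibrewise \cite[Ch.~4, 6]{vdD}.

\begin{definition}
Let $Z_\gamma:=B_\gamma\times\C^r$. A pair $(b,v)\in Z_\gamma$ is \emph{cyclic} if no proper subspace reducing $b$ contains $v$. We denote the set of cyclic pairs by $C_\gamma$. \hfill$\oslash$
\end{definition}

The group $U(r)$ acts freely on $C_\gamma$, because the fixed space of a unitary stabilizing $(b,v)$ reduces $b$ and contains $v$.

\begin{lemma}\label{cyclic}
We have $\sum_\gamma e_c(C_\gamma/U(r))\,\bx^\gamma=\prod_\gamma(1-\bx^\gamma)^{re_\gamma}$.
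\end{lemma}
\begin{proof}
By Lemma \ref{sums} ii), $\coprod_\gamma B_\gamma/U(r)$ is in bijection with the union of all symmetric powers of $\coprod_\gamma M_\gamma^*$. Let $b=\bigoplus b_i\otimes\C^{m_i}$ with $b_i$ of rank $r_i$. A vector $v=(v_i)$ is cyclic exactly when each $v_i\in\C^{r_i}\otimes\C^{m_i}$ has rank $m_i$. Modulo $U(m_i)$, such a $v_i$ is an $m_i$-dimensional subspace of $\C^{r_i}$ with a positive definite Hermitian form. These forms make up a cell of dimension $m_i^2$. So the fibre of $C_\gamma/U(r)\to B_\gamma/U(r)$ over $b$ has
\[
e_c=\prod_i(-1)^{m_i}\binom{r_i}{m_i}.
\]
The $i$th factor is the coefficient of $u^{m_i}$ in $(1-u)^{r_i}$. The ordered configuration space of $s$ points in a set with $e_c=e$ has $e_c=e(e-1)\cdots(e-s+1)$. The lemma now follows from \eqref{ec} and the binomial series.
\end{proof}

For collections $P=(P_\gamma)$ and $P'=(P'_\gamma)$ of spaces with unitary actions, put
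\[
(P*P')_\delta:=\coprod_{\gamma+\gamma'=\delta}U(r+r')\times_{U(r)\times U(r')}(P_\gamma\times P'_{\gamma'}).
\]
This product is associative. For every $(b,v)$ there is a smallest reducing subspace containing $v$, by Lemma \ref{sums} ii). Therefore orthogonal sum is an equivariant bijection $C*B\to Z$. Let $B_+$ be the part of $B$ of positive rank, and put $Y^j:=Z*B_+^{*j}$. We get equivariant bijections
\begin{equation}\label{telescope}
(C*B_+^{*j})\sqcup(C*B_+^{*(j+1)})\longrightarrow Y^j.
\end{equation}

Orthogonal decompositions of $\C^r$ are the same as flags. So $Y^j_\gamma$ parametrizes flags $0\subset F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_j=\C^r$ together with elements
\[
v\in F_0,\qquad b_0\in B(F_0),\qquad b_i\in B(F_i/F_{i-1})\quad(1\leq i\leq j)
\]
of total class $\gamma$. This description makes no use of the metric. It exhibits $Y^j_\gamma$ as a complex variety with an algebraic action of $\GL_r$ extending that of $U(r)$. It is a union of Zariski locally trivial bundles over flag varieties, whose classes are $(L)_r/\prod_i(L)_{r_i}$. Hence
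\begin{equation}\label{Yclass}
\sum_\gamma\frac{[Y^j_\gamma]}{(L)_r}\,\bx^\gamma=\rA_{\mathrm{rk}}(\rA-1)^j,\qquad\sum_{j,\gamma}(-1)^j\frac{[Y^j_\gamma]}{(L)_r}\,\bx^\gamma=\frac{\rA_{\mathrm{rk}}}{\rA}.
\end{equation}
Note that $Y^j_\gamma$ is empty for $j>r$. Let $T\subset\GL_r$ be the diagonal torus.

\begin{lemma}\label{cancel}
For every closed subgroup $1\neq G\subset T$ we have $\sum_j(-1)^j[(Y^j_\gamma)^G]=0$.
\end{lemma}
\begin{proof}
Write $\C^r=\bigoplus_\chi V_\chi$, where $\chi$ runs over the trivial character 1 and the characters of $G$ which occur. By Lemma \ref{sums} i), a point of $Y^j_\gamma$ is fixed exactly when the flag is graded, each $b_i$ is the direct sum of its graded pieces, and $v\in V_1$.

Take a separate set of variables $\bx_\chi$ for each $\chi$, and put $\Pi:=\prod_\chi\rA(\bx_\chi)$. As in \eqref{Yclass}, the quotient $[(Y^j_\gamma)^G]/\prod_\chi(L)_{\dim V_\chi}$ is the sum of the coefficients of $\prod_\chi\bx_\chi^{\gamma_\chi}$ in
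\[
\frac{\rA_{\mathrm{rk}}(\bx_1)}{\rA(\bx_1)}\,\Pi\,(\Pi-1)^j,
\]
taken over all $(\gamma_\chi)$ with $\sum\gamma_\chi=\gamma$ and $\mathrm{rk}(\gamma_\chi)=\dim V_\chi$. The alternating sum of these series over $j$ is $\rA_{\mathrm{rk}}(\bx_1)/\rA(\bx_1)$, which involves no $\bx_\chi$ with $\chi\neq1$. Since $G\neq1$, we have $V_\chi\neq0$ for some $\chi\neq1$. So the relevant coefficients vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary}]
Fix $\gamma$ and let $K:=T\cap U(r)$. Every non-trivial algebraic subgroup of $T$ meets $K$ non-trivially. So $T$ and $K$ act freely on the same open subset $Y^{j,\circ}_\gamma\subset Y^j_\gamma$.

Only finitely many subgroups of $T$ occur as stabilizers on the $Y^j_\gamma$, and the fixed loci of $G$ and $G'$ intersect in the fixed locus of $GG'$. Inclusion--exclusion and Lemma \ref{cancel} give
\[
\sum_j(-1)^j[Y_\gamma^{j,\circ}]=\sum_j(-1)^j[Y^j_\gamma].
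\]
A variety $Y$ with free $T$-action can be stratified by products $T\times Y'$. Since $T/K\cong\R^r$, the quotient $[Y]/(1-L)^r$ is a polynomial with value $e_c(Y/K)$ at $L=1$. Restrict the bijections \eqref{telescope} to the $K$-free loci and take the alternating sum. As $e(U(r)/K)=r!$, we find
\[
r!\,e_c(C_\gamma/U(r))=e_c(C_\gamma/K)=\sum_j(-1)^je_c(Y^{j,\circ}_\gamma/K)=\frac{\sum_j(-1)^j[Y^j_\gamma]}{(1-L)^r}\Big|_{L=1}.
\]
The value of $(L)_r/(1-L)^r$ at $L=1$ is $r!$. So \eqref{Yclass} and Lemma \ref{cyclic} prove the theorem for $\lambda=\mathrm{rk}$.

For general $\lambda$, write $\log\rA=\sum l_\gamma\bx^\gamma$ and put $\bar e_\gamma:=\sum_{m\mid\gamma}e_{\gamma/m}/m^2$. Then
\[
\log\frac{\rA_\lambda}{\rA}=\sum_\gamma(L^{\lambda(\gamma)}-1)\,l_\gamma\bx^\gamma,\qquad\log\prod_\gamma(1-\bx^\gamma)^{\lambda(\gamma)e_\gamma}=-\sum_\gamma\lambda(\gamma)\bar e_\gamma\bx^\gamma.
\]
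All $\gamma$ in these sums have positive rank. The case $\lambda=\mathrm{rk}$ therefore says that $(1-L)l_\gamma$ is regular at $L=1$ with value $\bar e_\gamma$. This implies the general case.
\end{proof}

\section{Instantons of any rank on connected sums of projective planes}

We now derive a difference equation for $\rA$ and set $L=1$. The effect of the quadratic twist $L^Q$ on such limits is familiar from \cite{KS,Rei}.

\begin{proof}[Proof of Theorem \ref{allrank}]
Expand $x\phi_L(z;q,t)=\sum_{\beta,m}f_{\beta,m}(L)\,\bx^\beta z^m$. Here $\beta\in\Lambda$ has rank 1, the $f_{\beta,m}$ are polynomials, and finitely many $m$ occur for each $\beta$. Write $\rA=\sum_\gamma L^{Q(\gamma)}a_\gamma\bx^\gamma$. Proposition \ref{classes} gives
\[
(1-L^{\mathrm{rk}(\delta)})\,a_\delta=\sum_{\beta+\gamma=\delta}\sum_mf_{\beta,m}\,L^{m\,\mathrm{rk}(\gamma)}a_\gamma.
\]
For $\beta=(1,b,h)$ and $\gamma=(r,c,k)$, the expression
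\[
\lambda_\beta(\gamma):=Q(\beta+\gamma)-Q(\beta)-Q(\gamma)=k+\Big(h-\frac12\sum_jb^{(j)}\Big)r-\sum_j\Big(b^{(j)}+\frac12\Big)c^{(j)}
\]
is linear in $\gamma$. Multiplying the recursion by $L^{Q(\delta)}\bx^\delta$ and summing gives
\[
\rA-\rA_{\mathrm{rk}}=\sum_{\beta,m}f_{\beta,m}\,L^{Q(\beta)}\,\bx^\beta\,\rA_{m\,\mathrm{rk}+\lambda_\beta}.
\]
Divide by $\rA$ and apply Theorem \ref{unitary}. The result is
\[
1-z=xw\,(s_1\cdots s_n)^{-1/2}\,\phi_1\big(z;\,qz,\,(t_jz^{-1/2}s_j^{-1})_j\big),
\]
which is the stated equation. The coefficient of $x^r$ on the left is $r\sum_{c,k}e_{(r,c,k)}t^cq^k$ plus terms coming from lower ranks. On the right only lower ranks occur.
\end{proof}

On $S^4$ we abbreviate $(r,0,k)$ by $(r,k)$.

\begin{corollary}\label{sphere}
Let
\[
P(z):=\prod_{m\geq1}\frac{(1-q^mz^m)^{2m}}{(1-q^mz^{m-1})^{m-1}(1-q^mz^{m+1})^{m+1}}.
\]
On $S^4$, the number $r^2\,\bar e_{(r,k)}$ is the coefficient of $u^{r-1}q^k$ in $P(1-u)^r/(1-u)$.
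\end{corollary}
\begin{proof}
For $n=0$, the numerator of \eqref{product} consists of the factors $1-L^aq^m$ with $r(m-1)+2\leq a\leq rm+1$. The denominator consists of those with $rm+1\leq a\leq r(m+1)$. So passing from $r$ to $r+1$ multiplies \eqref{product} by $P_L(L^r)$, where
\[
P_L(z):=\prod_{m\geq1}\frac{\prod_{i=1}^{m}(1-L^{i+1}z^mq^m)(1-L^iz^mq^m)}{\prod_{i=1}^{m-1}(1-L^{i+1}z^{m-1}q^m)\prod_{i=1}^{m+1}(1-L^iz^{m+1}q^m)}.
\]
The previous argument, now without a twist, gives $1-z=xP(z)$. We have $-\log z=\sum r\bar e_\gamma\bx^\gamma$, so the result follows by Lagrange inversion in $u=1-z$.
\end{proof}

\noindent\textbf{Example 1.} On $S^4$ we obtain
\[
\rH_{2,0}=E_1,\qquad\rH_{3,0}=2E_1^2+DE_1-E_1.
\]
The first formula is Furuta's theorem. The first values of $e(M^*_{r,0,k})$ are:
\begin{center}
\begin{tabular}{|c|ccccc|}
\hline
&$r=2$&$r=3$&$r=4$&$r=5$&$r=6$\\\hline
$k=1$&1&0&0&0&0\\
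$k=2$&2&4&2&0&0\\
$k=3$&2&12&28&28&10\\\hline
\end{tabular}
\end{center}
\medskip

For general $n$ it is convenient to rewrite Theorem \ref{allrank} as a differential equation. Put
\[
\rW=\sum_{r\geq1}\rW_rx^r:=\sum_\gamma\bar e_\gamma\bx^\gamma,\qquad v:=\log z=-x\partial_x\rW,\qquad\partial_j:=t_j\partial_{t_j}.
\]
Then $\log w=-D\rW$ and $\log s_j=-\partial_j\rW$. The logarithm of the product over $m$ in the theorem is
\[
\sum_{m,d\geq1}\frac{q^{md}e^{mdv}}{d}\big(e^{dv}+n-(n+1)e^{-dv}\big)=\sum_{i\geq1,\,l\geq0}\frac{\alpha_i}{l!}\,v^{i+l}D^lE_i,
\]
where $\alpha_i:=(1-(-1)^i(n+1))/i!$. In particular $\alpha_1=n+2=e(X_n)$. The equation becomes
\begin{equation}\label{pde}
\begin{split}
1-e^v={}&x\exp\Big(-D\rW+\sum_{i,l}\frac{\alpha_i}{l!}\,v^{i+l}D^lE_i\Big)\\
&\times\prod_{j=1}^n\sum_{b\in\Z}q^{b^2/2}t_j^b\exp\Big(\tfrac12b(b+1)v+(b+\tfrac12)\partial_j\rW\Big).
\end{split}
\end{equation}

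\noindent\textbf{Example 2.} The coefficient of $x$ in \eqref{pde} gives $\rW_1=\theta:=\sum_{b\in\Z^n}q^{|b|^2/2}t^b$, which counts line bundles. The coefficient of $x^2$ gives
\[
-\rW_2=\frac{e(X_n)}2E_1\theta^2+\frac14\sum_{a,b\in\Z^n}(|a-b|^2-1)\,q^{(|a|^2+|b|^2)/2}\,t^{a+b}.
\]
The terms with $a=b$ in the last sum are exactly the multiple cover terms. Removing them and setting $c=a+b$ and $\xi=a-b$ gives the formula of Theorem \ref{rank2} for the conformally K\"ahler metrics on $X_n$.

\section{Rank 2 instantons on definite four-manifolds}

In this section $X$ and $c$ are as in Theorem \ref{rank2}. A compact manifold of odd dimension has half the Euler characteristic of its boundary. We use a stratified version of this fact, in the spirit of D.~Sullivan \cite{Sul}, and show that only strata with reducible background contribute.

\subsection{The Uhlenbeck compactification}\label{sec:strata}

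Let $M_\kappa\supset M^*_\kappa$ be the moduli spaces of all and of irreducible rank 2 instantons with first Chern class $c$ and charge $\kappa$. An instanton $A$ has a stabilizer $\Gamma_A\subset SU(2)$, a deformation space $H^1_A$ and an obstruction space $H^2_A$. They satisfy
\[
\dim H^1_A-\dim\Gamma_A-\dim H^2_A=8\kappa-3.
\]
The metric is $c$-regular if $H_A^2=0$ for all $A$ and all $\kappa$. This holds for generic metrics when $X$ is simply connected \cite[Sect.~4.3]{DK}. It also holds for generic metrics when $c^2\not\equiv0\bmod4$, since there are then no projectively flat connections; see \cite[Sect.~2]{KrM} and \cite[Sect.~3]{Tel}. From now on we fix a $c$-regular metric, so $M^*_\kappa$ is a manifold of odd dimension $8\kappa-3$.

Since $b^+=b_1=0$, every line bundle carries exactly one instanton up to gauge. So reducible instantons correspond to unordered pairs $\{\ell,c-\ell\}$ in $H^2(X,\Z)$. The charge is $-\xi^2/4$, where $\xi=2\ell-c$. There are three types of instantons:
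\begin{enumerate}
\item[(I)] $A$ is irreducible and $\Gamma_A=\{\pm1\}$.
\item[(II)] $\xi\neq0$ and $\Gamma_A=U(1)$. Then $H^1_A\cong\C^{d}$ with $d=-\xi^2-1$, and $\Gamma_A/\{\pm1\}$ acts on it by scalar multiplication.
\item[(III)] $\xi=0$ and $\Gamma_A=SU(2)$. Then $H^1_A=0$.
\end{enumerate}
The Euler characteristic of $SU(2)/\Gamma_A$ is $0,2,1$ respectively. In each case this is the number of classes $\ell$ which give rise to $A$.

The space of ideal instantons $\overline M_\kappa=\coprod_{j\geq0}M_{\kappa-j}\times\operatorname{Sym}^jX$ is compact and metrizable \cite[Sect.~4.4]{DK}. Write its points as $([A],\sum_{i=1}^sk_ix_i)$ with distinct $x_i$. Fixing the type of $A$ and the multiplicities $k_i$ divides $\overline M_\kappa$ into finitely many strata, which are manifolds.

Let $B_k$ be the space of framed $SU(2)$-instantons of charge $k>0$ on $S^4$. It is a principal $SO(3)$-bundle over the unframed moduli space. By Furuta's theorem (Example 1 above),
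\begin{equation}\label{furuta}
e(B_k/SU(2))=\sigma_0(k),\qquad e(B_k)=0.
\end{equation}
Let $\overline B_k\supset B_k$ be the space of framed ideal instantons with ideal points in $\R^4$. Translation and scaling identify it with the product of $\R^4$ and a cone. Its base point is the trivial connection with all the charge at $0$.

The following is the gluing theorem of Taubes \cite{Tau}, in the form given by R.~Friedman and J.~W.~Morgan \cite[Ch.~III, Sect.~3.4]{FM}. For reducible backgrounds see also \cite{KoM} and \cite[Sect.~1]{Len}.\footnote{The analysis of gluing maps along the lower strata is examined further by P.~Feehan and T.~Leness \cite{FL}. We use one chart at a time. The comparison of overlapping charts, which is the difficulty discussed in \cite{Len}, is not needed.}

\begin{theorem}[Gluing theorem]\label{gluing}
Let $p=([A],\sum_{i=1}^sk_ix_i)\in\overline M_\kappa$ with $H^2_A=0$. A neighbourhood of $p$ is homeomorphic to a neighbourhood of the base point in
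\[
\big(H^1_A\times\overline B_{k_1}\times\cdots\times\overline B_{k_s}\big)/\Gamma_A.
\]
The homeomorphism respects strata, where the model is stratified by stabilizers in $\Gamma_A$ and by the multiplicities of the ideal points.
\end{theorem}

In particular, $M^*_\kappa$ corresponds to the subset $N_p$ of $(H^1_A\times\prod_iB_{k_i})/\Gamma_A$ where the stabilizer is $\{\pm1\}$.

\subsection{Euler characteristics}

By Theorem \ref{gluing}, $\overline M_\kappa$ is locally the product of a stratum and a semi-algebraic stratified cone. It is compact, so constructible sheaves on it have finitely generated cohomology \cite[Sect.~V.3]{Bor}. The following standard argument allows us to avoid triangulating it.

\begin{lemma}\label{localsystem}
Let $\cL$ be a local system of $\FF_2$-vector spaces of rank $m$ on a stratum $S$. Then $\sum_i(-1)^i\dim H^i_c(S,\cL)=m\,e_c(S)$.
\end{lemma}
\begin{proof}
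We may assume that $S$ is connected. The monodromy group $G$ is finite. Let $\widetilde S\to S$ be the corresponding cover and put $K^\bullet:=R\Gamma_c(\widetilde S,\Z)$. For every $G$-module $V$, the complex $K^\bullet\otimes^L_{\Z[G]}V$ computes $H_c^*(S,V)$. So $K^\bullet$ has finite Tor-dimension. Its cohomology is finitely generated, so it is represented by a bounded complex of finitely generated projective $\Z[G]$-modules. By R.~G.~Swan's theorem \cite{Swa}, such modules become free over $\FF_2[G]$ after reduction modulo 2. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank2}]
Let $\iota:M^*_\kappa\to\overline M_\kappa$ be the inclusion. By Theorem \ref{gluing}, the cohomology sheaves of $R\iota_*\FF_2$ are locally constant on the strata, with stalk $H^*(N_p,\FF_2)$ at $p$. Computing the hypercohomology stratum by stratum and using Lemma \ref{localsystem} gives
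\[
e(M^*_\kappa)=e_c(M_\kappa^*)+\sum_{S\neq M^*_\kappa}e_c(S)\,e(N_S),
\]
where $N_S:=N_p$ for any $p\in S$. By Poincar\'e duality $e_c(M^*_\kappa)=-e(M^*_\kappa)$. Hence
\begin{equation}\label{half}
2e(M^*_\kappa)=\sum_{S\neq M_\kappa^*}e_c(S)\,e(N_S).
\end{equation}

First suppose $s\geq1$. The group $\Gamma_A/\{\pm1\}$ acts freely on $B_{k_1}$. So $N_p$ fibres over $B_{k_1}/\Gamma_A$ with fibre $H^1_A\times\prod_{i\geq2}B_{k_i}$. In turn, $B_{k_1}/\Gamma_A$ fibres over $B_{k_1}/SU(2)$ with fibre $SU(2)/\Gamma_A$. By \eqref{furuta}, $e(N_p)=0$ for $s\geq2$, while for $s=1$
\[
e(N_p)=\sigma_0(k_1)\,e(SU(2)/\Gamma_A).
\]
Thus only the sets $\{[A]\}\times X$ with $A$ reducible contribute. Their total contribution to \eqref{half} is
\[
e(X)\sum_{\ell\,:\,-\xi^2<4\kappa}\sigma_0(\kappa+\xi^2/4).
\]

Now suppose $s=0$. Then $p=[A]$ is a reducible instanton of charge $\kappa$. For type III the space $N_p$ is empty. For type II it is $(\C^d\setminus0)/U(1)$, which has Euler characteristic $d=-\xi^2-1$. Each instanton of type II comes from two classes $\ell$, so the total contribution is
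\[
\frac12\sum_{\ell\,:\,\xi\neq0,\ -\xi^2=4\kappa}(-\xi^2-1).
\]
Adding the two contributions and dividing by 2 proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{river}]
Use Theorem \ref{rank2} for a generic metric and Example 2 of Section 4 for the Fubini--Study metric. We have $e(X)=3$ and $-\xi^2=B^2$, where $B$ runs over the integers congruent to $\Delta$ modulo 2. For $B^2<\Delta$, there are $\sigma_0((\Delta-B^2)/4)$ pairs $A>0>C$ with $B^2-4AC=\Delta$. So the first sum in the theorem contributes $\frac32R(\Delta)$. The second contributes only when $B=\pm\sqrt\Delta$.
\end{proof}

\noindent\textbf{Example 1.} Consider the quadratic form
\[
\delta(w_1,w_2,w_3):=\sum_iw_i^2-2\sum_{i<j}w_iw_j=(w_1+w_2-w_3)^2-4w_1w_2.
\]
On $\PP^2$, the Euler characteristic is the number of positive integer triples with $\delta=-\Delta$ which satisfy the strict triangle inequalities \cite[Sect.~7.2]{GJK}. Now let $\Delta$ be a non-square and consider integer triples with $\delta=+\Delta$. No $w_i$ vanishes, and there are $R(\Delta)$ triples with $w_1>0>w_2$. A triple of mixed signs has exactly one cyclic index $i$ with $w_i>0>w_{i+1}$. So on $\Pb$ the Euler characteristic is the number of triples of mixed signs with $\delta=\Delta$, up to overall sign. \\

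\noindent\textbf{Example 2.} Let $X$ be a fake projective plane with reversed orientation and let $c^2$ be odd. For a generic metric and non-square $\Delta=4\kappa$, Theorem \ref{rank2} gives
\[
e(M^*_{2,c,\kappa})=\tfrac32\,|H_1(X,\Z)|\,R(\Delta).
\]

\section{Modular properties}

We need two facts about the series $E_j$, $j\geq1$. The first is that
\begin{equation}\label{period}
\psi_j(\tau):=E_j(-1/\tau)-\tau^jE_j(\tau)
\end{equation}
extends holomorphically to $\C\setminus(-\infty,0]$. For even $j$ it is a polynomial. For odd $j$ see S.~Bettin and B.~Conrey \cite[Thm.~1]{BC}.

The second concerns $q=e^{-h}$ with $h\to0^+$. The Mellin transform of $E_j$ is $\Gamma(s)\zeta(s)\zeta(s-j+1)$. All its poles are simple, except for $j=s=1$. So $E_j$ for $j\geq2$ and $E_1+h^{-1}\log h$ have asymptotic expansions in integer powers of $h$, which can be differentiated termwise.

\begin{proof}[Proof of Theorem \ref{modular}]
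i) Let $\cR_r$ be the span of the series
\[
P\cdot\sum_{a_1,\ldots,a_r\in\Z^n}p(a_1,\ldots,a_r)\,q^{\sum|a_i|^2/2}\,t^{\sum a_i},
\]
where $p$ is a polynomial and $P$ is a polynomial in the $D^lE_j$. Then $\cR_r\cR_{r'}\subset\cR_{r+r'}$, and $\cR_r$ is preserved by $D$ and the $\partial_j$. Induction on $r$ in \eqref{pde} gives $\rW_r\in\cR_r$. The coefficient of $t^c$ in $\rW_r$ is $(-1)^{r-1}q^{|c|^2/2r}\,\overline\rH_{r,c}$. If $\sum a_i=c$, then $\sum|a_i|^2-|c|^2/r=\sum|a_i-c/r|^2$. The vectors $(a_i-c/r)_i$ run over a coset of $A_{r-1}^{\oplus n}$ in its dual, which proves i).

ii) Let the entries of $F$ be all products of a monomial in the $D^lE_j$ and a theta series of such a coset with a monomial insertion. We bound $l$, $j$ and both degrees by a sufficiently large constant. Each entry is an eigenfunction of $\tau\mapsto\tau+1$.

By Poisson summation, $\tau\mapsto-1/\tau$ sends each of these theta series to a combination of them whose coefficients are polynomials in $\tau^{1/2}$. Differentiating \eqref{period} expresses $(D^lE_j)(-1/\tau)$ in terms of $1,E_j,\ldots,D^lE_j$, with coefficients holomorphic on $\C\setminus(-\infty,0]$. Multiplying these relations gives $\Omega$.

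iii) In the recursion \eqref{pde}, regard the $D^lE_j$ as independent symbols. Give each $D^lE_1$ degree 1, give $x$ degree $-1$, and give everything else degree 0. By induction on $r$, every term of $\rW_rx^r$ has degree at most $-1$. So the only term in the exponents of \eqref{pde} which can have degree 0 is $\alpha_1vE_1$. The part $v_0$ of $v$ of degree $-1$ therefore satisfies
\[
-v_0=x\theta\exp(e(X)E_1v_0).
\]
By Lagrange inversion,
\[
(-1)^{r-1}\rW_r=\frac{r^{r-2}}{r!}\big(e(X)E_1\big)^{r-1}\theta^r+\big(\text{terms with at most $r-2$ factors $D^lE_1$}\big).
\]

By Poisson summation, the theta series have asymptotic expansions in powers of $h^{1/2}$, and the expansion of one without insertion is non-zero. So the expansion of $\overline\rH_{r,c}(e^{-h})$ is a polynomial in $\log h$ of degree exactly $r-1$, whose coefficients are Laurent series in $h^{1/2}$. The same holds for $\rH_{r,c}$, since the multiple cover terms have lower rank.

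On the other hand, a sum of quasimodular forms meromorphic at the cusps can be expanded at the cusp $0$. There it is a finite sum of powers of $h$ times Laurent series in $e^{-a/h}$, for some $a>0$. Multiplying by powers of $q$ and $\eta$ creates no logarithms. Since $r-1\geq1$, this proves iii).

Finally, the series of Theorem \ref{rank2} has the form $\frac12e(X)E_1\Theta+D\Theta-\frac14\Theta$ plus a constant. Here $\Theta$ is a positive multiple of the theta series of a coset of a definite lattice, and $e(X)\geq2$. The proofs of ii) and iii) apply to it without change.
\end{proof}

\end{document}
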